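\documentclass{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{obs}[thm]{Observation}
\newtheorem{exmp}[thm]{Example}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\newcommand{\co}{\operatorname{co}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}

\begin{document}

\title[Exact stability of Brunn--Minkowski]{Exact stability of Brunn--Minkowski for equal sets, and the optimal constant for homothetic regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every measurable $A\subset\R^n$ of finite positive measure satisfies
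$|A+A|\ge\bigl(2^n+1-(1-\omega)_+^n\bigr)|A|$, where $\omega=|\co(A)\setminus A|/|A|$. Equality is attained for every $n$ and every finite $\omega$. This extends the continuous form of Freiman's $3k-4$ theorem to all dimensions. We also show that in the stability theorem of van Hintum, Spink and Tiba for $tA+(1-t)A$, the infimum of the admissible dimensional constants is $2^{n-1}/n$.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $|\cdot|$ is outer Lebesgue measure, $x_+=\max(x,0)$, and $A\subset\R^n$ is measurable with $0<|A|<\infty$. The Brunn--Minkowski inequality gives $|tA+(1-t)A|\ge|A|$ for $t\in(0,1)$, with equality only when $A$ fills its convex hull $\co(A)$ up to a null set. The stability problem for homothetic sets asks for a bound on
$$\omega(A)=\frac{|\co(A)\setminus A|}{|A|}\in[0,\infty]$$
in terms of the deficit in this inequality. We solve the problem exactly for $t=\frac12$.

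\begin{thm}\label{main}
For all $n\ge2$ and all $A\subset\R^n$,
$$|A+A|\ge\Bigl(2^n+1-\bigl(1-\omega(A)\bigr)_+^n\Bigr)|A|.$$
For every $\omega\in[0,\infty)$, equality holds for some $A$ with $\omega(A)=\omega$.
\end{thm}

In particular,
$$|A+A|\ge 2^n|A|+\min\{|A|,\,|\co(A)\setminus A|\}.$$
For $n=1$ the two inequalities coincide, and are the continuous form of Freiman's $3k-4$ theorem \cite{Freiman,Ruzsa}.

In higher dimensions, qualitative stability is due to Christ \cite{Christ}, and the first quantitative bounds to Figalli and Jerison \cite{FJ1,FJ2}. The latter authors conjectured a linear bound for equal sets and proved it for $n\le3$ \cite{FJ3}. Van Hintum, Spink and Tiba \cite{HST} proved it in all dimensions, for homothetic sets and small deficit. They placed the best dimensional constant between $2^{n-1}/n$ and $(4n)^{5n}$ and raised the question of its growth rate. They later found the optimal constant for semisums of hypographs in dimensions $n\le4$ \cite{HSTsup}. Van Hintum and Keevash \cite{HK,HKloc} showed that $\omega(A)$ is bounded as soon as the relative deficit is below $t^n$, where $t\le\frac12$. This threshold is optimal, and the bound in \cite{HK} is $t^{-O(n^2)}$. Figalli, van Hintum and Tiba \cite{FHT} proved linear stability for two arbitrary sets, with constant $t^{-O(n^8)}$. To our knowledge, no constant of size $e^{O(n)}$ was known for equal sets.

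\subsection{Main theorems}
Following \cite{HST}, write
$$D(A;t)=tA+(1-t)A,\qquad \delta(A;t)=|D(A;t)\setminus A|.$$
The result we improve is the following.

\begin{thm}[\cite{HST}]\label{old}
Let $n\ge2$, $\tau\in(0,\frac12]$ and $C_n=(4n)^{5n}$. There is $\Delta_n(\tau)>0$ such that $|\co(A)\setminus A|\le C_n\tau^{-1}\delta(A;t)$ whenever $t\in[\tau,1-\tau]$ and $\delta(A;t)\le\Delta_n(\tau)|A|$.
\end{thm}

In this notation, Theorem \ref{main} reads as follows.

\begin{cor}
If $\delta=\delta(A;\frac12)/|A|<2^{-n}$, then
$$\omega(A)\le1-(1-2^n\delta)^{1/n}.$$
The right side is at most $2^n\delta$, and is asymptotic to $2^n\delta/n$ as $\delta\to0$.
\end{cor}

\begin{exmp}\label{example}
Let $T=\co\{0,e_1,\dots,e_n\}$ and $A=T\cup\{(1+\omega)e_n\}$. Then $\omega(A)=\omega$. Apart from one point, $A+A$ is the union of $2T$ and $T+(1+\omega)e_n$, and these simplices overlap in volume $(1-\omega)_+^n|T|$. So equality holds in Theorem \ref{main}.
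\end{exmp}

For general $t$ we determine the best $C_n$ in Theorem \ref{old}. Put
\begin{equation}\label{defq}
q_n(t)=n\sum_{j\ge1}\Bigl[(1-jt)_+^{n-1}-\Bigl(1-\frac{jt}{1-t}\Bigr)_+^{n-1}\Bigr]\qquad(n\ge2).
\end{equation}
This is a positive continuous function on $(0,1)$, and $q_n(\frac12)=n2^{1-n}$.

\begin{thm}\label{general}
Let $n\ge2$, $\tau\in(0,\frac12]$ and $\varepsilon>0$. There is $\Delta>0$ such that if $t\in[\tau,1-\tau]$ and $\delta(A;t)\le\Delta|A|$, then
\begin{equation}\label{gen1}
|\co(A)\setminus A|\le\frac{1+\varepsilon}{t\,q_n(t)}\,\delta(A;t).
\end{equation}
If also $t\le\frac12$, then
\begin{equation}\label{gen2}
|\co(A)\setminus A|\le(1+\varepsilon)\min\Bigl\{\frac{2^{n-1}}n,\ (1-t)^{1-n}\Bigr\}\,t^{-1}\delta(A;t).
\end{equation}
Theorem \ref{old} holds with a given value of $C_n$ if and only if $C_n>2^{n-1}/n$.
\end{thm}

Our proof of Theorem \ref{general} gives no explicit $\Delta$, and for an individual $t\ne\frac12$ we do not determine the exact constant. Section \ref{sharp} describes how close \eqref{gen1} and \eqref{gen2} come.

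\subsection{Outline}

\subsubsection{Initial reduction}
Instead of cutting $\co(A)$ into simplices, we replace it by a single simplex of the same volume, without changing $|A|$ or increasing $|A+A|$. To do this, we view the lattice points of $pA$ as monomials over a field of characteristic $p$ and expand their span in generic polynomials $g_1,\dots,g_{n-1}$. The powers $g_i^p$ lie in this span, and they become vertices of the simplex. Compressions then make the new set monotone.

Expansion along a flag is the idea behind Newton--Okounkov bodies \cite{KK}. The treatment of the last direction follows Castelnuovo's method \cite[Chapter III]{ACGH}; see \cite{BCZ} for related work on Freiman's theorem in function fields. Our compressions retain the vertices by reducing modulo the length of an edge. This device goes back to Ruzsa \cite{Ruzsa} and is applied to fibres in \cite{HK}.

\subsubsection{Moving a vertex}
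We take an extremal counterexample to Theorem \ref{main} and push one vertex inwards. Extremality forces the slice of $A+A$ at the height of that vertex to be small. A one-dimensional coupling then shows that $A+A$ has so much volume below this slice that $A$ is not a counterexample.

\subsubsection{General $t$}
We triangulate $\co(A)$ as in \cite{HST}. In each simplex a compactness argument turns the missing set into a measure on a facet. We estimate this measure by coupling uniform points of a simplex, using a decomposition into slices of cubes like the one in \cite{HSTsup}.

\section{Initial reduction}

Put $k=n-1$, $\N=\{0,1,\dots\}$, $e_0=0$, $V=\{e_0,\dots,e_n\}$ and $T=\co(V)$. Write $\|x\|$ for the sum of the coordinates of $x$, and $s_j(x)=x_j+\dots+x_n$. Write $x\preceq y$ if $s_j(x)\le s_j(y)$ for $1\le j\le n$.

A nonempty compact set $B\subset\R_{\ge0}^n$ is \emph{shifted} if $x\in\R^n_{\ge0}$ and $x\preceq y\in B$ imply $x\in B$. Equivalently, $B$ is closed under the moves $x\mapsto x+r(e_{j-1}-e_j)$ with $0\le r\le x_j$. Shifted subsets of $\N^n$ are defined in the same way, with integer moves. Shifted sets are down-sets for the coordinatewise order. A sum of shifted sets is shifted, since a move can be shared between the summands. We set
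$$U(B)=(B+B)\cup(B+V),$$
which differs from $(B\cup V)+(B\cup V)$ by a finite set.

\begin{obs}\label{compact}
The shifted subsets of $T$ form a compact family in the Hausdorff metric, on which $|B|$ and $|U(B)|$ are continuous.

Indeed, closure under the moves passes to limits. If down-sets $X,X'\subset[0,2]^n$ are at Hausdorff distance at most $r$, then $X\cap X'$ contains a translate of $X\cap[r,2]^n$, so $|X\triangle X'|=O_n(r)$. Apply this to $B$ and to $B+B$.
\end{obs}

\begin{thm}\label{reduction}
For every compact $A\subset\R^n$ of positive measure there is a shifted set $B\subset T$ with
$$\frac{|B|}{|T|}=\frac{|A|}{|\co(A)|},\qquad\frac{|U(B)|}{|T|}\le\frac{|A+A|}{|\co(A)|}.$$
\end{thm}

We need two algebraic lemmas. The first is a case of the linear Kneser theorem of Hou, Leung and Xiang \cite{HLX}. Here $XY$ denotes the span of all products.

\begin{lem}\label{kneser}
Let $L/\K$ be a finite field extension with no intermediate fields. Then nonzero $\K$-subspaces $X,Y\subset L$ satisfy $\dim XY\ge\min\{[L:\K],\ \dim X+\dim Y-1\}$.
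\end{lem}

\begin{proof}
Induct on $\dim Y$. We may assume that $1\in Y$ and $\dim Y\ge2$. If $XY\subset X$, then $X$ is a module over $\K(Y)=L$, so $X=L$. Otherwise choose $e\in X$ with $eY\not\subset X$, and put $X'=X+eY$ and $Y'=Y\cap e^{-1}X$. Then $X'Y'\subset XY$, the sum of the dimensions is unchanged, and $1\le\dim Y'<\dim Y$.
\end{proof}

Suppose for now that $A$ is a finite union of closed unit lattice cubes. Put $P=\co(A)$, $d=n!|P|$ and $\mathcal A_m=mA\cap\Z^n$, where $mA$ is the dilate. Let $p$ be a large prime. Consider
$$g_i=\sum_{a\in\mathcal A_1}c_{i,a}\,\xi^a\eta\quad(1\le i\le k),\qquad f_m=\sum_{a\in\mathcal A_m}c'_{m,a}\,\xi^a\eta^m\quad(m\in\{p,3p\}).$$
Here $\xi=(\xi_1,\dots,\xi_n)$ and $\eta$ are variables, and the coefficients form a family $\mathbf c$ of independent indeterminates. Let $\K=\F_p(\mathbf c)$, and let $R=\bigoplus_{j\ge0}R_j$, where $R_j$ is the $\K$-span of the monomials $\xi^a\eta^j$ with $a\in jP\cap\Z^n$.

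By Hochster's theorem that normal affine semigroup rings are Cohen--Macaulay \cite{Hochster}, $R$ is Cohen--Macaulay of dimension $n+1$. Its Hilbert series is the Ehrhart series of $P$. This has the form $h^*(X)/(1-X)^{n+1}$, where the polynomial $h^*$ depends only on $P$ and $h^*(1)=d$. Put $S=R/(g_1,\dots,g_k)$.

\begin{lem}\label{generic}
Let $m\in\{p,3p\}$.
\begin{enumerate}
\item The sequence $g_1,\dots,g_k,f_m$ is regular, and $\dim S_j=dj+O(1)$ uniformly in $p$.
\item The ring $S/(f_m)$ embeds as a graded ring in $L[\eta^{\pm1}]$, where $L/\K$ is a field extension of degree $dm$ with no intermediate fields. Every monomial has nonzero image.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\bar S=S/(f_m)$. For a vertex $a$ of $P$ put $y_a=\xi^a\eta$. Every monomial of positive degree has a power that is a product of the $y_a$. So the $y_a$ generate an ideal whose radical is the irrelevant ideal $\mathfrak m$.

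Work first over $\F_p[\mathbf c]$ in place of $\K$. After inverting $y_a$, the $n$ equations $g_i=f_m=0$ just eliminate the indeterminates $c_{i,a}$ and $c'_{m,ma}$. The resulting ring is therefore a domain of transcendence degree $\#\mathbf c+1$ over $\F_p$, in which every monomial is nonzero. Localizing, we see that $\bar S[y_a^{-1}]$ is either zero or a one-dimensional domain in which every monomial is nonzero. Hence $\dim\bar S\le1$, and equality holds by Krull's theorem. Since $R$ is Cohen--Macaulay, the sequence is regular and $\bar S$ is Cohen--Macaulay. The Hilbert series now gives (1), and also $\dim\bar S_j=dm$ for large $j$.

Let $y=\prod_ay_a$. An element of $\bar S$ killed by a power of $y$ vanishes in every $\bar S[y_a^{-1}]$. It is then killed by a power of $\mathfrak m$, so it is zero. Thus $\bar S$ embeds in the one-dimensional domain $\bar S[y^{-1}]$. Inverting $y$ inverts all monomials, so this domain is $L[\eta^{\pm1}]$, where
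$$L=\K[\xi^{\pm1}]/(g_1,\dots,g_k,f_m)\big|_{\eta=1}.$$
Then $L$ is a zero-dimensional domain, hence a finite field extension of $\K$. Clearing denominators shows that $\bar S_j=L\eta^j$ when $j$ is a large multiple of $\deg y$. So $[L:\K]=dm$.

Choose a lattice cube $b+[0,1]^n\subset A$. The field $L$ is a localization of the domain $\F_p[\mathbf c,\xi^{\pm1}]/(g_1,\dots,g_k,f_m)|_{\eta=1}$. The Jacobian determinant of the $n$ equations with respect to $\xi$ is nonzero in this domain: it equals $1$ under the specialization
$$g_i=\xi^b(\xi_i-1),\qquad f_m=\xi^{mb}(\xi_n-1),\qquad\xi=(1,\dots,1).$$
Hence $L/\K$ is separable, and $L\otimes_\K L$ is a product of fields.

This tensor product is obtained by imposing the equations at two points $\xi,\xi'$. After inverting $\xi_j-\xi_j'$, the equations eliminate two coefficients of each polynomial, namely those with exponents $b,b+e_j$ in $g_i$ and those with exponents $mb,mb+e_j$ in $f_m$. As before, $(L\otimes_\K L)[(\xi_j-\xi_j')^{-1}]$ is either zero or a domain in which every $\xi_i-\xi_i'$ is nonzero. So $L\otimes_\K L$ has at most one factor besides the diagonal one. A field $M$ strictly between $\K$ and $L$ would give two non-injective surjections $L\otimes_\K L\to L\otimes_ML\to L$, and hence at least three factors.
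\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Replace $A$ by the union of the cubes of a fine grid that meet it. As the mesh tends to zero, the volumes of the set, its sumset and its hull converge to those for $A$. By Observation \ref{compact} and scaling, we may therefore assume that $A$ is as above. Implied constants below depend only on $A$.

\emph{Step 1: expansion in the $g_i$.}
Order $\N^k$ first by $\|x\|$ and then lexicographically. Let $I_x$ and $I_x^+$ be the ideals of $R$ generated by the products $g^y$ with $y\ge x$ and $y>x$, respectively. Since the $g_i$ form a regular sequence, $I_x/I_x^+$ is a free $S$-module with basis $g^x$. For a subspace $E\subset R_j$, let $E(x)\subset S_{j-\|x\|}$ be the image of $E\cap I_x$ in $I_x/I_x^+\cong S$. Then
$$\dim E=\sum_x\dim E(x),\qquad E(x)E'(y)\subset(EE')(x+y).$$

Let $W\subset R_p$ be spanned by the monomials $\xi^a\eta^p$ with $a\in\mathcal A_p$. Put $w(x)=\dim W(x)$ and $u(z)=\dim(W^2)(z)$. Then
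\begin{equation}\label{counts}
\sum_xw(x)=|A|p^n+O(p^k),\qquad\sum_zu(z)=\#(\mathcal A_p+\mathcal A_p)\le|A+A|p^n+O(p^k).
\end{equation}
Also $w(x)\le d(p-\|x\|)+O(1)$ for $\|x\|\le p$, and $w(x)=0$ otherwise. We have $w(0)\ge2$, since the images of $f_p$ and of a monomial are independent.

In characteristic $p$ we have $g_i^p\in W$, so $1\in W(pe_i)$. Therefore
\begin{equation}\label{frob}
u(y+pe_i)\ge w(y)\qquad(1\le i\le k).
\end{equation}
Now let $z=x+y$ with $w(x),w(y)\ge2$. For $m\in\{p,3p\}$, reduction modulo $f_m$ lowers the dimension of each of $W(x)$ and $W(y)$ by at most one, for reasons of degree. By Lemmas \ref{kneser} and \ref{generic}, the image of $(W^2)(z)$ modulo $f_m$ has dimension at least $\min\{dm,w(x)+w(y)-3\}$. For $m=p$ the kernel contains $f_pW(z)$, which has dimension $w(z)$. The two choices of $m$ give
\begin{equation}\label{fibres}
u(z)\ge w(x)+w(y)-3,\qquad u(z)\ge w(z)+\min\{dp,\ w(x)+w(y)-3\}.
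\end{equation}

\emph{Step 2: a subset of the lattice simplex.}
Let $h(x)=\lfloor w(x)/d\rfloor-C$ and
$$\mathcal B=\{(x,j)\in\N^k\times\N:j\le h(x)\}.$$
Here the constant integer $C\ge3$ is chosen so large that every point of $\mathcal B$ has coordinate sum less than $p$. Write $U_p(\mathcal B)=(\mathcal B+\mathcal B)\cup(\mathcal B+pV)$.

The fibre of $U_p(\mathcal B)$ over $z\in\N^k$ consists of the integers in $[0,\sigma)\cup[p,p+\beta)$. Here $\beta=(h(z)+1)_+$, and $\sigma$ is the largest of $\beta$, the numbers $h(z-pe_i)+1$ with $z-pe_i\in\N^k$, and the numbers $h(x)+h(y)+1$ with $x+y=z$ and $h(x),h(y)\ge0$. The size of the fibre is
\begin{equation}\label{size}
\max\{\sigma,\ \min(\sigma,p)+\beta\}.
\end{equation}
We claim that this is at most $u(z)/d$. If $\beta=0$, this follows from \eqref{frob} and \eqref{fibres}. If $\beta>0$, then $\|z\|<p$, so no term $h(z-pe_i)$ occurs. Hence $d\sigma\le w(x)+w(y)-3$ for some $x+y=z$ with $w(x),w(y)\ge2$; take $x=0$ if $\sigma=\beta$. The claim again follows from \eqref{fibres}. By \eqref{counts},
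\begin{equation}\label{counts2}
\#\mathcal B=\frac{|A|}dp^n+O(p^k),\qquad\#U_p(\mathcal B)\le\frac{|A+A|}dp^n+O(p^k).
\end{equation}

\emph{Step 3: compression.}
Fix $1\le j\le n$, and parametrize the lattice lines parallel to $e_j-e_{j-1}$ by their $j$-th coordinate. On each such line, replace the points of $\mathcal B$ by equally many points with parameters $0,1,2,\dots$. The new set still lies in $\{x\in\N^n:\|x\|<p\}$. We show that $\#U_p(\mathcal B)$ does not increase.

Fix a line $\ell$. Let $Z$ be the set of parameters of $\mathcal B$ on the line $\ell-pe_j=\ell-pe_{j-1}$, and let $\beta=\#Z$. The parameter set of $U_p(\mathcal B)\cap\ell$ is the union of $Z+p$, the parameter sets of $\mathcal B\cap(\ell-pe_i)$ for $i\ne j$ (which include $Z$), and various sums $X+Y$ with nonempty $X,Y\subset\{0,\dots,p-1\}$. Let $\sigma$ be the largest of the numbers $\#(\mathcal B\cap(\ell-pe_i))$ and $\#X+\#Y-1$.

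After compression, the size of this union is exactly \eqref{size}. Before compression it has at least $\sigma$ elements. By the Cauchy--Davenport theorem it also meets at least $\min(\sigma,p)$ residue classes modulo $p$, and it meets the $\beta$ classes of $Z$ twice. So its size is at least \eqref{size}, as required.

Each compression that changes $\mathcal B$ decreases $\sum_{x\in\mathcal B}\sum_js_j(x)$. After finitely many steps we obtain a shifted $\mathcal B$ satisfying \eqref{counts2}.

\emph{Step 4: the limit.}
For $x\in\R^n_{\ge0}$ define $\hat x\in\N^n$ by $s_j(\hat x)=\lceil ps_j(x)\rceil$. The set
$$B=\{x\in\R^n_{\ge0}:\hat x\in\mathcal B\}=\{x\in\R^n_{\ge0}:px\preceq y\text{ for some }y\in\mathcal B\}$$
is a shifted subset of $T$. Since $\mathcal B+\mathcal B$ is shifted, $z\in U(B)$ implies $\hat z\in U_p(\mathcal B)$. Each fibre of $x\mapsto\hat x$ has volume at most $p^{-n}$, with equality over points with no zero coordinate. Thus $|B|=|A|/d+o(1)$ and $|U(B)|\le|A+A|/d+o(1)$. As $|T|=|P|/d$, we conclude by letting $p\to\infty$ and using Observation \ref{compact}.
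\end{proof}

\section{Setup and technical lemmas}

Let $\vol$ and $\area$ be $n!$ and $k!$ times Lebesgue measure on $\R^n$ and $\R^k$, respectively. For $X\subset\R^n$ write $X[s]=\{x\in\R^k:(x,s)\in X\}$, so that $\vol(X)=n\int\area(X[s])\,ds$. Let $H=\co\{e_1,\dots,e_n\}$. The area of a subset of $H$ means the area of its projection along $e_n$. Thus $\vol(T)=\area(H)=1$.

In this section $B\subset T$ is shifted, and
$$b=\vol(B)\in(0,1),\qquad\omega=\frac1b-1,\qquad\Lambda=(B+B)[1],\qquad\lambda=\area(\Lambda)^{1/k}.$$

Call a probability law on $[0,\ell]$ \emph{decreasing} if it consists of a nonincreasing density and possibly an atom at $0$. We use the following form of a theorem of Wang and Wang \cite{WW} and of Pebody \cite{Pebody}.

\begin{lem}\label{mix}
Three decreasing laws on $[0,\ell]$ whose means add up to $\ell$ can be coupled so that their sum is identically $\ell$.
\end{lem}

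\begin{proof}
Pebody \cite[Theorem 4]{Pebody} proves that three laws on $\{0,\dots,N\}$ with nonincreasing probabilities, whose means add up to $N$, can be coupled with constant sum. A decreasing law on $[0,\ell]$ is that of a uniform point of $[0,\xi]$, for some random $\xi\in[0,\ell]$. Round $N\xi/\ell$ randomly to an adjacent integer, preserving its mean, and choose a uniform integer between $0$ and the result. Apply Pebody's theorem to the three laws so obtained, rescale, and take a weak limit as $N\to\infty$.
\end{proof}

The next lemma says that if $\Lambda$ is small, then $B+B$ is large below height $1$.

\begin{lem}\label{truncated}
If $\lambda\le1-\omega$, then $\vol\bigl((B+B)\cap\{z_n\le1\}\bigr)\ge(2^n-\lambda^n)b$.
\end{lem}

\begin{proof}
The slices of $B$ and of $B+B$ decrease with height. If $\lambda=0$, the left side is $\vol(B+B)\ge2^nb$. So assume that $\lambda>0$, and let $\rho=\area(B[0])^{1/k}\le1$. If $(x,s)\in B$ and $s<1$, then $(x/(1-s),0)\preceq(x,s)$. Hence $B[s]\subset(1-s)B[0]$ and $b\le\rho^k$. It follows that $\lambda\le1-\omega<b\le\rho$. In particular
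$$m=\frac{\lambda^n}{2k\rho-n\lambda}$$
is positive and finite.

We first construct a measure $\pi$ on $[0,\rho]^2$ whose two marginals both equal $(2^k+m\rho^{-k})\,d(r^k)$, and whose image under $(r,r')\mapsto r+r'$ is
$$(\lambda^k+m)\,\delta_\lambda+\mathbf 1_{(\lambda,2\rho]}\,d(r^k).$$
Here $\delta_\lambda$ is the unit mass at $\lambda$. Both prescribed measures have mass $(2\rho)^k+m$. By the choice of $m$, the first moment of the second is twice that of the first.

Start with the image of $k(r^{k-1}-\lambda^{k-1})\mathbf 1_{(\lambda,2\rho]}\,dr$ under $r\mapsto(r/2,r/2)$. What remains of each marginal has the nondecreasing density
$$2k\min(2r,\lambda)^{k-1}+m\rho^{-k}kr^{k-1}\qquad(0\le r\le\rho).$$
What remains of the prescribed image is an atom at $\lambda$ and a constant density on $[\lambda,2\rho]$. Let $X,Y,Z$ have these three remaining laws, normalized. Then $\rho-X$, $\rho-Y$ and $Z-\lambda$ have decreasing laws on $[0,2\rho-\lambda]$, and their means add up to $2\rho-\lambda$. Lemma \ref{mix} couples them with $X+Y=Z$, which completes the construction of $\pi$.

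Now define nonincreasing functions on $(0,\rho]$ and $(0,2\rho]$ by
$$\alpha(r)=\max\{s:\area(B[s])\ge r^k\},\qquad\beta(r)=\max\{s:\area((B+B)[s])\ge r^k\}.$$
Brunn--Minkowski in $\R^k$ gives $\alpha(r)+\alpha(r')\le\beta(r+r')$. Also $\beta\ge1$ on $(0,\lambda]$ and $\beta<1$ on $(\lambda,2\rho]$. Since $\alpha$ is continuous at almost every $r$, we get $\alpha(r)+\alpha(r')\le1$ for $\pi$-almost every pair with $r+r'=\lambda$. We have $b=n\int_0^\rho\alpha\,d(r^k)$, so integrating $\alpha(r)+\alpha(r')$ against $\pi$ gives
$$2(2^k+m\rho^{-k})\frac bn\le\lambda^k+m+\int_\lambda^{2\rho}\beta\,d(r^k).$$
Therefore
$$\vol\bigl((B+B)\cap\{z_n\le1\}\bigr)\ge n\lambda^k+n\int_\lambda^{2\rho}\beta\,d(r^k)\ge2^nb-m(n-2b\rho^{-k}).$$
Finally, $\rho^{-k}+k\rho\ge n$ by the AM--GM inequality, and $2b-1=b(1-\omega)\ge b\lambda$. Hence
$$n-2b\rho^{-k}\le2bk\rho-n(2b-1)\le b(2k\rho-n\lambda)=b\lambda^n/m.\qedhere$$
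\end{proof}

We now move the vertex $e_n$. For $0\le\eta<1$ let
$$A_\eta=B\cup\{e_1,\dots,e_k,(1-\eta)e_n\}.$$

\begin{lem}\label{vertex}
There is $\theta>0$ such that $1-\theta\eta\le\vol(\co(A_\eta))<1$ for $0<\eta<1$. Moreover, $\vol(A_\eta+A_\eta)$ is nonincreasing in $\eta$, and
$$\liminf_{\eta\downarrow0}\frac{\vol(A_0+A_0)-\vol(A_\eta+A_\eta)}\eta\ge n\theta\lambda^k.$$
\end{lem}

\begin{proof}
Let $K=\co\bigl((B\cap H)\cup\{e_1,\dots,e_k\}\bigr)$, $\kappa=\area(K)$ and $\theta=1-\kappa$. Since $B\ne T$, we have $e_n\notin B$. So $\theta>0$, and $\vol(\co(A_\eta))<1$ for $\eta>0$.

The cone $C=\co(K\cup\{0\})$ has $\vol(C)=\kappa$ and contains the base $T\cap\{x_n=0\}$. If $x$ is the top point of $C$ on a line parallel to $e_n$, then this line meets $T\setminus C$ in length $1-\|x\|$. The point $x+(1-\|x\|)(1-\eta)e_n$ lies in $\co(A_\eta)$. Hence $\vol(\co(A_\eta))\ge\kappa+(1-\eta)(1-\kappa)=1-\theta\eta$.

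Next let $Z=\{w\in H:w+e_n\in B+B\}$ and $\zeta=\area(Z)$. Let $h(z)$ and $u(z)$ be the heights of $B$ and $B+B$ over $z\in B[0]$. Suppose that $w\in\R^n_{\ge0}$ and $w+e_n=x+y$ with $x,y\in B$. Since $x+(1-\|x\|)e_n\preceq e_n$, we have $w+(1-\|x\|)e_n\preceq y$. So $w+(1-\|x\|)e_n\in B$, and likewise with $y$ in place of $x$. It follows that $\Lambda\subset B[0]$ and that $1\le u\le1+h$ on $\Lambda$. It also follows that $u(z)=1+h(z)$ forces $\|x\|=\|y\|=1$ for $w=(z,h(z))$, so that $z$ lies in the projection of $Z$.

Up to a null set, $A_\eta+A_\eta$ depends on $\eta$ only over $B[0]$, where its fibre is $[0,u]\cup[1-\eta,1-\eta+h]$. The length of this fibre is nonincreasing in $\eta$. Over $\Lambda$ it has dropped by $\min(\eta,1+h-u)$ from its value at $\eta=0$. By Fatou's lemma, the lower limit in the statement is at least $n(\lambda^k-\zeta)$. It remains to prove $\zeta\le\lambda^k\kappa$. We assume that $\zeta>0$ and show that
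\begin{equation}\label{two}
\zeta^{(k-1)/k}\le\lambda^k\qquad\text{and}\qquad\zeta^{1/k}\le\kappa.
\end{equation}

For $k=1$ we have $e_1\in Z$, so $\lambda=1$ and the first inequality holds. Let $k\ge2$, and let $\tilde Z\subset[0,1]^k$ consist of all permutations of the vectors $(s_2(w),\dots,s_n(w))$ with $w\in Z$. This is a symmetric down-set of Lebesgue measure $\zeta$. Its projections to the coordinate hyperplanes all equal $Y=\{v:(v,0)\in\tilde Z\}$, so $|Y|\ge\zeta^{(k-1)/k}$ by the Loomis--Whitney inequality.

Suppose that $z\in\R^k_{\ge0}$ has tail sums $1\ge v_1\ge\dots\ge v_k$ with $(v_2,\dots,v_k)\in Y$. Then $(1-v_2,z_2,\dots,z_k,0)\in Z$, and so $z\in\Lambda$. Thus $\area(\Lambda)$ is at least the measure of the set of points of $[0,1]^k$ whose $k-1$ smallest coordinates form a point of $Y$. That set contains $Y\times[0,1]$, which proves the first inequality in \eqref{two}.

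For the second, note that $\frac12(Z+e_n)\subset K\cap\{x_n\ge\frac12\}$. By Brunn--Minkowski, $\psi(s)=\area(K\cap\{x_n\ge s\})^{1/k}$ is concave on $[0,\frac12]$. As $K$ contains the whole face $H\cap\{x_n=0\}$, the right derivative of $\psi^k$ at $0$ is $-k$. Hence
$$\tfrac12\zeta^{1/k}\le\psi(\tfrac12)\le\kappa^{1/k}\Bigl(1-\frac1{2\kappa}\Bigr).$$
The left side is positive, so $\zeta^{1/k}\le2-1/\kappa\le\kappa$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{proof}[Proof of Theorem \ref{main}]
Equality is attained in Example \ref{example}. For the inequality we may assume that $A$ is compact, because $|A|$ and $|\co(A)|$ can be approximated simultaneously by compact subsets of $A$.

Let $\varphi(\omega)=1-(1-\omega)_+^n$, a nondecreasing $C^1$ function. Suppose that the theorem fails. Then for some $\varepsilon>0$ the functional
$$\Phi(A)=\frac{|A+A|}{|A|}-2^n-\varphi(\omega(A))+\varepsilon\,\omega(A)$$
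takes a negative value. Since $|A+A|\ge2^n|A|$, the inequality $\Phi(A)<0$ implies $0<\omega(A)<1/\varepsilon$. By Theorem \ref{reduction} and Observation \ref{compact}, $\Phi$ attains its minimum over all compact sets of positive measure at some $A_0=B\cup V$, where $B\subset T$ is shifted and $0<\vol(B)<1$. We use the notation of the previous section for this $B$.

By Lemma \ref{vertex}, $\omega_\eta=\omega(A_\eta)$ satisfies $\omega-\theta\eta/b\le\omega_\eta<\omega$ for $\eta>0$. Since $\Phi(A_\eta)\ge\Phi(A_0)$,
$$0\le\frac{\vol(A_0+A_0)-\vol(A_\eta+A_\eta)}b\le\varphi(\omega)-\varphi(\omega_\eta)-\varepsilon(\omega-\omega_\eta).$$
Dividing by $\omega-\omega_\eta$ and letting $\eta\downarrow0$ gives $\varphi'(\omega)\ge\varepsilon$, so $\omega<1$. Dividing by $\eta$ instead, and using Lemma \ref{vertex} again, gives
$$n\theta\lambda^k\le\theta\varphi'(\omega)=n\theta(1-\omega)^k.$$
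Thus $\lambda\le1-\omega$, and Lemma \ref{truncated} applies. The set $A_0+A_0$ contains $B+e_n$, which lies in $\{z_n\ge1\}$. Hence
$$\vol(A_0+A_0)\ge b+(2^n-\lambda^n)b\ge(2^n+\varphi(\omega))b,$$
contradicting $\Phi(A_0)<0$.
\end{proof}

\section{Proof of Theorem \ref{general}}

We prove \eqref{gen1} here, and the remaining assertions in Section \ref{sharp}. Let
$$H_m=\{x\in\R^m_{\ge0}:\|x\|=1\},\qquad Q_r=\{x\in[0,1]^m:\|x\|=r\}.$$
The lattice version of the following lemma is due to Keevash and Lim \cite{KL}. We give a direct proof of the continuous version.

\begin{lem}\label{slices}
Let $m\ge2$, and let $r_1,r_2,r_3>0$ have sum $m$. There are random vectors $X_j$, uniform on $Q_{r_j}$, with $X_1+X_2+X_3=(1,\dots,1)$. In particular, $X_1+X_2$ is uniform on $Q_{r_1+r_2}$.
\end{lem}

\begin{proof}
Three uniform laws on centred intervals can be coupled with sum zero if the lengths satisfy the triangle inequalities. Indeed, take vectors $v_1+v_2+v_3=0$ in $\R^3$ of half these lengths, and take their inner products with one uniformly random unit vector.

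Start with any random triple $X_j\in Q_{r_j}$ that has the required sum and whose marginals have bounded densities. For instance, perturb the three centres by $\xi,\xi,-2\xi$, with $\xi$ uniform on a small ball in the hyperplane $\|x\|=0$. Now repeat the following step. Choose a uniformly random pair of coordinates $i\ne i'$. Let $\sigma_j$ be the sum of these two coordinates of $X_j$, so that $\sigma_1+\sigma_2+\sigma_3=2$. Given $\sigma_j$, the $i$-th coordinate of $X_j$ can range over an interval with centre $\sigma_j/2$ and length $\operatorname{dist}(\sigma_j,2\Z)$. These lengths satisfy the triangle inequalities. So we can resample each $X_j$ uniformly on its segment in direction $e_i-e_{i'}$, while preserving $X_1+X_2+X_3$.

Each step acts on the density of $X_j$ by a fixed average of orthogonal projections in $L^2(Q_{r_j})$. The powers of this operator converge strongly to the projection onto the functions fixed by all those projections. Such functions have zero distributional derivative in every direction $e_i-e_{i'}$, so they are constant. Any weak limit point of the joint laws is the required coupling.
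\end{proof}

Set $q_1(t)=1$.

\begin{lem}\label{coupling}
Let $m\ge1$ and $t\in(0,1)$. There are random points $X,Y\in H_m$ and an event $\mathcal V$ of probability $q_m(t)$ such that $Y$ and $tX+(1-t)Y$ are uniform, $X$ is a vertex on $\mathcal V$, and $X$ is conditionally uniform off $\mathcal V$. Moreover, $q_m(t)\ge q_{m+1}(t)$.
\end{lem}

\begin{proof}
The coupling is trivial for $m=1$, so let $m\ge2$. Put $N=(1-t)/t$. Let $y$ and $z$ be uniform on $NH_m$ and $(N+1)H_m$, and write $J(x)=\sum_i\lfloor x_i\rfloor$. By \eqref{defq},
$$\E J(z)-\E J(y)=q_m(t).$$
Given $J(y)=j$, the integer part of $y$ is uniform on $\{a\in\N^m:\|a\|=j\}$, and the fractional part is independent of it and uniform on $Q_{N-j}$. The same holds for $z$ with $N+1$ in place of $N$.

By scaling, $J(y)$ is stochastically dominated by $J(z)$. For $j\ge0$, the probability that $J(z)=j+1$ is a constant times $\frac{j+m}{j+1}$ times the probability that $J(y)=j$. This factor decreases in $j$, so $J(z)$ is stochastically dominated by $J(y)+1$. The quantile coupling therefore has $J(z)-J(y)\in\{0,1\}$. Let $\mathcal V$ be the event that the difference is $1$; it has probability $q_m(t)$.

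Now condition on $J(y)=j$ and on $J(z)$. On $\mathcal V$, sample $y$ and put $z=y+e_i$ with probability $(\lfloor y_i\rfloor+1)/(j+m)$. This gives $z$ the correct conditional law. Off $\mathcal V$, give $y$ and $z$ the same integer part, and use Lemma \ref{slices} to couple their fractional parts so that $z-y$ is uniform on $Q_1=H_m$. Then $X=z-y$ and $Y=y/N$ are as required, since $tX+(1-t)Y=tz$.

For the last assertion, we may assume that $m\ge2$. Triangulate $H_m\times[0,1]$ using only its vertices, and choose a simplex with probability proportional to its volume. Apply the coupling for $m+1$ in that simplex, and project to $H_m$. We obtain $X,Y$ such that $Y$ and $tX+(1-t)Y$ are uniform, and $X$ is a vertex with probability at least $q_{m+1}(t)$. The difference $J(X+NY)-J(NY)$ is nonnegative, and it equals $1$ when $X$ is a vertex. Its mean is $q_m(t)$.
\end{proof}

\begin{lem}\label{simplex}
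Given $n,\tau$ and $\varepsilon>0$, there is $\xi\in(0,1)$ such that for every $t\in[\tau,1-\tau]$ and every compact $A$ with $(1-\xi)T\cup V\subset A\subset T$,
$$|T\setminus D(A;t)|\le\bigl(1-tq_n(t)+\varepsilon\bigr)|T\setminus A|.$$
\end{lem}

\begin{proof}
Otherwise there are counterexamples $A_j,t_j$ with $\xi_j\to0$ and $t_j\to t$. Let $\mu_j$ and $\nu_j$ be Lebesgue measure on $T\setminus A_j$ and on $T\setminus D(A_j;t_j)$, both divided by $|T\setminus A_j|$. Along a subsequence they converge weakly to measures $\mu,\nu$ on $H$, with $\mu(H)=1$ and $\nu(H)\ge1-tq_n(t)+\varepsilon$. We obtain a contradiction by proving
\begin{equation}\label{face}
\nu(G)\le(1-tq_n(t))\,\mu(G)
\end{equation}
for the relative interior $G$ of every face of $H$, including $H$ itself.

Let this face have vertices $e_i$ for $i\in I$, and put $m=\#I$. For $x\in G$ and small $h>0$ let
$$T(x,h)=\{w\in T:w_i\ge x_i-h\text{ for all }i\in I\}=x-h\sum_{i\in I}e_i+mhT.$$
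Apply Brunn--Minkowski to $A_j\cap T(x,h)$ and $A_j\cap T(y,h)$. For fixed $h$ the missing volumes tend to zero, so linearizing gives
$$\nu_j\bigl(T(t_jx+(1-t_j)y,h)\bigr)\le t_j\mu_j(T(x,h))+(1-t_j)\mu_j(T(y,h))+o(1).$$
Pass to the weak limit, with any $h'<h$ on the left, and then let $h\downarrow h'$. We get
\begin{equation}\label{lim1}
\nu\bigl(T(tx+(1-t)y,h)\bigr)\le t\mu(T(x,h))+(1-t)\mu(T(y,h)).
\end{equation}
In the same way, the inclusion $t_je_i+(1-t_j)A_j\subset D(A_j;t_j)$ gives, for $i\in I$,
\begin{equation}\label{lim2}
\nu\bigl(T(te_i+(1-t)y,(1-t)h)\bigr)\le(1-t)^n\mu(T(y,h)).
\end{equation}

Let $\mathcal L$ be the uniform probability measure on $G$, so that $\mathcal L(T(x,h))=(mh)^{m-1}$. In \eqref{lim1} take $x=z+(1-t)v$ and $y=z-tv$, and average over $v$ in a small ball parallel to $G$. By Fubini's theorem, $\nu(T(z,h))=O(h^{m-1})$ locally uniformly in $z\in G$. Hence $\nu|_G$ has a density $g$ with respect to $\mathcal L$.

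Let $f$ be the density of the absolutely continuous part of $\mu$ with respect to $\mathcal L$. The sets $T(x,h)$ are comparable to balls in $T$ centred at $x$. By the differentiation theorem, $f$ and $g$ are therefore $\mathcal L$-almost everywhere the limits of $\mu(T(x,h))/(mh)^{m-1}$ and $\nu(T(x,h))/(mh)^{m-1}$. At points where this holds, \eqref{lim1} and \eqref{lim2} yield
$$g(tx+(1-t)y)\le tf(x)+(1-t)f(y),\qquad g(te_i+(1-t)y)\le(1-t)^{n-m+1}f(y)\le(1-t)f(y).$$
Take expectations in the coupling of Lemma \ref{coupling}, using the second inequality on $\mathcal V$ and the first off $\mathcal V$. This gives $\int g\,d\mathcal L\le(1-tq_m(t))\int f\,d\mathcal L$. Since $q_m\ge q_n$, we obtain \eqref{face}.
\end{proof}

\begin{proof}[Proof of \eqref{gen1}]
By Theorem \ref{old}, choosing $\Delta$ small makes $\omega(A)$ as small as we wish. If $A'\subset A$ is compact, then $\delta(A';t)\le\delta(A;t)+|A\setminus A'|$. So by approximation from inside we may assume that $A$ is compact and that $P=\co(A)$ is a polytope. Put the origin at the centroid of $P$, so that $-P\subset nP$.

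Let $\xi$ be given by Lemma \ref{simplex} for a small $\varepsilon'>0$, and let $r=\tau\xi$. For $z\in(1-r)P$ and $v\in\frac rnP$, both $z+(1-t)v$ and $z-tv$ lie in $P$. If $z\notin D(A;t)$, then for each $v$ one of these two points is outside $A$, so $(r/n)^n|P|\le2\tau^{-n}|P\setminus A|$. This is impossible for small $\Delta$. Hence $(1-r)P\subset D(A;t)$, and consequently $A^+=A\cup(1-\xi)P$ satisfies $D(A^+;t)=D(A;t)$.

Triangulate $\partial P$ using its vertices and cone from the origin. Applying Lemma \ref{simplex} to $A^+$ in each simplex and summing gives
$$|P\setminus A|-\delta(A;t)=|P\setminus D(A;t)|\le(1-tq_n(t)+\varepsilon')|P\setminus A|.$$
Since $tq_n(t)$ is bounded away from zero on $[\tau,1-\tau]$, this proves \eqref{gen1}.
\end{proof}

\section{Sharpness of $C_n$}\label{sharp}

\begin{lem}\label{qbounds}
We have $q_n(t)\ge(1-t)^{n-1}$ for $n\ge2$. If $n\ge3$ and $t\le\frac12$, then also $q_n(t)\ge n2^{1-n}$.
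\end{lem}

\begin{proof}
Put $N=(1-t)/t$, $\gamma=1/(1-t)=1+1/N$, $x_j=(1-j/N)_+$ and $\Sigma=\sum_{j\ge1}x_j^k$. Since $(1-jt)_+=x_{j-1}/\gamma$,
$$q_n(t)=n\gamma^{-k}\bigl(1-(\gamma^k-1)\Sigma\bigr).$$
The binomial theorem gives $x_{j-1}^n-x_j^n\ge(\gamma^n-1)x_j^k$. Summing, we get $\Sigma\le1/(\gamma^n-1)$. As $(\gamma^k-1)/(\gamma^n-1)\le k/n$, the first bound follows.

For the second, the intervals $[(1-j/N)_+,(1-j/(N+1))_+]$ have disjoint interiors. If $I$ is their union, then $q_n(t)/n=\int_Id(s^k)$. Substitute $v=s^2$. For $k\ge2$ the weight $v^{k/2-1}$ is nondecreasing, so $q_n(t)/n\ge(q_3(t)/3)^{k/2}$. It thus suffices to show that $q_3(t)\ge\frac34$ when $N\ge1$.

Let $\beta(x)=x(x-\frac12)(x-1)$, and let $\vartheta$ be the fractional part of $N$. Since $3\sum_{j\ge1}(N-j)_+^2=\beta(N)-\beta(\vartheta)$,
$$q_3(t)=1-\frac1{2N(N+1)}+\beta(\vartheta)\Bigl(\frac1{N^2}-\frac1{(N+1)^2}\Bigr).$$
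If $\vartheta\le\frac12$, then $\beta(\vartheta)\ge0$ and $q_3(t)\ge\frac34$. Otherwise $N\ge\frac32$ and $|\beta(\vartheta)|\le\frac18$, so $q_3(t)\ge1-\frac2{15}-\frac1{18}>\frac34$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{general}]
For $n\ge3$, \eqref{gen2} follows from \eqref{gen1} and Lemma \ref{qbounds}. For $n=2$, apply \eqref{gen1} with $1-t$ in place of $t$, and note that $(1-t)q_2(1-t)=2t(1-t)\ge t$.

Since $D(A;t)=D(A;1-t)$, it follows that every $C_n>2^{n-1}/n$ is admissible in Theorem \ref{old}. Conversely, for $t=\tau=\frac12$ and arbitrarily small $\omega>0$, Example \ref{example} has
$$\delta(A;\tfrac12)=2^{-n}\bigl(1-(1-\omega)^n\bigr)|A|<n2^{-n}|\co(A)\setminus A|.$$
So no $C_n\le2^{n-1}/n$ is admissible.
\end{proof}

For $t\le\frac12$ and $\omega\to0$, the same example has
$$\delta(A;t)\sim n\bigl(t(1-t)^{n-1}+(1-2t)t^{n-1}\bigr)\,|\co(A)\setminus A|.$$
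Thus, apart from the factor $1+\varepsilon$, the constant in \eqref{gen2} is within a factor $2n$ of optimal for every $t$. For fixed $t$ and $n\to\infty$ we have $q_n(t)\sim n(1-t)^{n-1}$, so the constant in \eqref{gen1} is asymptotically optimal. We leave the following open.

\begin{quest}
For fixed $n\ge2$ and $t\ne\frac12$, what is the least value of $\delta(A;t)/|A|$ among sets with a given $\omega(A)$?
\end{quest}

\end{document}
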